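# Krieger's generator theorem for Borel actions of countable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a countably infinite group act in a Borel way, with infinite orbits, on a standard Borel space. We prove that if every ergodic invariant probability measure has Rokhlin entropy less than $\log k$, then there is a Borel generating partition with $k$ pieces. No exceptional set is discarded. The theorem holds relative to a factor, and the distribution of the generator can be prescribed. For free actions we deduce a necessary and sufficient condition for the existence of a $k$-piece generator. For actions without invariant probability measures we also construct arbitrarily sparse generators and embeddings into shifts of finite type.

## 1. Introduction

Throughout, $G$ is a countably infinite group. A *$G$-space* is a standard Borel space with a Borel action of $G$. It is *aperiodic* if all orbits are infinite. An *embedding* is an injective equivariant Borel map. An *invariant measure* is an invariant Borel probability measure, and $\mathcal E(X)$ denotes the set of ergodic ones.

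For a countable set $I$, let $G$ act on $I^G$ by $(gz)(h)=z(hg)$. A Borel colouring $c:X\to I$ has an equivariant *code* $\hat c:X\to I^G$, given by $\hat c(x)(h)=c(hx)$. We write $\hat A$ for the code of the indicator of a set $A$. The colouring, or its partition, is a *generator* if $\hat c$ is injective, and a *$k$-generator* if also $|I|=k$.

Let $\pi:X\to Y$ be an equivariant Borel map, and let $\mathcal F$ be the pullback of the Borel $\sigma$-algebra of $Y$. The *relative Rokhlin entropy* of $\mu\in\mathcal E(X)$ is
$$h(\mu\mid\pi)=\inf_\gamma H_\mu(\gamma\mid\mathcal F).$$
Here $\gamma$ ranges over countable partitions whose translates, together with $\mathcal F$, generate the Borel sets modulo $\mu$. When $Y$ is a point we write $h(\mu)$. For free actions of amenable groups, $h(\mu)$ is the Kolmogorov–Sinai entropy.

### Previous results

* Tserunyan [T, Theorem 5.7] proved that a $G$-space with a $\sigma$-compact realization and no invariant measure has a 32-generator. This partially answered a question of Weiss.
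* Hochman [H2] proved that every $\mathbb Z$-space without invariant measures has a 2-generator, and embeds in every nontrivial mixing shift of finite type. Using [H1], he deduced that a free $\mathbb Z$-space has a $k$-generator if all its invariant measures have entropy below $\log k$. One Bernoulli measure of entropy $\log k$ is allowed as an exception.
* Hochman and Seward have announced that, for every $G$, a $G$-space without invariant measures has a 2-generator; see [FKSV, §4]. I know of no published proof, and this result is not used below.
* Seward [S1] proved, for every $G$ and a *single* nonatomic ergodic measure $\mu$ with $h(\mu\mid\pi)<H(p)$, that there is a relative generator with distribution $p$ *modulo $\mu$-null sets*.
* For $\mathbb Z^d$, Chandgotia and Meyerovitch [CM] proved embedding theorems modulo a set that is null for all invariant measures. Chandgotia and Unger [CU] obtained Borel embeddings of free parts of subshifts.

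### Results

**Theorem A.** *Let $X$ be an aperiodic $G$-space and $\pi:X\to Y$ an equivariant Borel map. Let $p=(p_i)_{i\in I}$ be a finite or countable probability vector with positive entries, where $|I|\ge2$. Suppose that*
$$h(\mu\mid\pi)<H(p)\qquad\text{for every }\mu\in\mathcal E(X).$$
*Then there is a Borel map $c:X\to I$ such that $(\pi,\hat c)$ is injective on all of $X$, and $\mu(c^{-1}(i))=p_i$ for every $i$ and every invariant measure $\mu$.*

*In particular, if $k\ge 2$ and $h(\mu)<\log k$ for all $\mu\in\mathcal E(X)$, then $X$ has a $k$-generator.*

No uniform entropy gap is assumed. The threshold is sharp, since a $k$-generator forces $h(\mu)\le\log k$. The theorems of Tserunyan and of Hochman–Seward follow from the case $\mathcal E(X)=\emptyset$. Seward's theorem quoted above is the case of one measure. For free actions we also settle the boundary case.

**Corollary 1.** *Let $k\ge2$. A free $G$-space has a $k$-generator if and only if $h(\mu)<\log k$ for every ergodic $\mu$, with at most one exception, which is isomorphic to the uniform Bernoulli shift on $k^G$.*

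Tserunyan's two conditional dichotomies for $\mathbb Z$ [T, Theorems 9.3 and 9.5] hold unconditionally for all groups.

**Corollary 2.** *Let $X$ be an aperiodic $G$-space.*

1. *$X$ has a finite generator if and only if no invariant measure has infinite Rokhlin entropy.*
2. *$X$ has a countable partition into invariant Borel sets with finite generators if and only if no ergodic invariant measure has infinite Rokhlin entropy.*

The next two theorems strengthen the 2-generator theorem in its own setting. For finite $K\subseteq G$, call $P\subseteq X$ *$K$-separated* if $y\notin Kx$ for all distinct $x,y\in P$.

**Theorem B.** *Let $X$ be a $G$-space without invariant measures. For every finite $K\subseteq G$ there is a $K$-separated Borel set $P$ such that $\{P,X\setminus P\}$ is a generator.*

**Theorem C.** *Let $\Omega$ be a strongly irreducible shift of finite type on which $G$ acts faithfully. A free $G$-space without invariant measures embeds in $\Omega$ if and only if it admits an equivariant Borel map to $\Omega$.*

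To my knowledge, these results are new for general $G$, apart from the special cases credited above. In particular, the case $K=\{1\}$ of Theorem B is the statement announced by Hochman and Seward. We do not decide the boundary case $h(\mu)=\log k$ for non-free actions.

## 2. Preliminaries

Fix an enumeration $G=\{g_0,g_1,\dots\}$. A Borel set is *negligible* if it is null for every invariant measure. Let $\mathrm{AP}\subseteq2^G$ be the set of points with infinite orbit. Besides basic descriptive set theory [K], we use the following facts.

* **(F1)** [V] The space $\mathcal E(X)$ is standard Borel, and every invariant measure is an average of ergodic ones. If $\mathcal E(X)\ne\emptyset$, there is an invariant Borel map $e:X\to\mathcal E(X)$ such that $X_\mu:=e^{-1}(\mu)$ has $\mu$-measure 1 for each $\mu\in\mathcal E(X)$.
* **(F2)** [KST, §4] A Borel graph of degree at most $\Delta<\infty$ has a Borel maximal independent set and a Borel proper $(\Delta+1)$-colouring.
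* **(F3)** [KM, Proposition 7.4] For each $n\geq 1$, a countable Borel equivalence relation with infinite classes has a Borel subequivalence relation whose classes all have size $n$.
* **(F4)** [T, Theorem 8.8] Every aperiodic $G$-space admits an equivariant Borel map to $\mathrm{AP}$.
* **(F5)** [T, Corollary 3.15] If $X$ admits an equivariant Borel map into a negligible subset of $k^G$, then $X$ has a $2k$-generator.

**Densities.** Apply (F1) to $2^G$ and put $\delta(z)=e(z)(\{w:w(1)=1\})$. For a Borel subset $C$ of any $G$-space $X$, define
$$d_x(C)=\delta(\hat C(x)).$$
This is an invariant Borel function of $x$. It depends only on $C\cap Gx$, and $d_x(X)=1$. For equivariant Borel $f$ we have $d_x(f^{-1}C)=d_{f(x)}(C)$. Factors of ergodic measures are ergodic, so for every $\mu\in\mathcal E(X)$,
$$d_x(C)=\mu(C)\quad\text{for $\mu$-almost every }x.\tag{1}$$

**Readability.** Given an equivariant map $f$ on $X$, a function on $X$ is *$f$-readable* if it is constant on the fibres of $f$. A set is readable if its indicator is. If $u$ and $\gamma:X\to G$ are readable, then so is $x\mapsto u(\gamma(x)x)$. In particular, codes of readable sets are readable.

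**Lemma 2.1 (blocks).** *Let $f:X\to Z$ be equivariant and Borel. Let $V_*\subseteq Z$ be a Borel set meeting every orbit in an infinite set, and put $V=f^{-1}(V_*)$. For each $n\geq1$ there are an $f$-readable Borel set $B\subseteq V$ and $f$-readable Borel maps $\gamma_i:B\to G$, $i<n$, such that*
$$(b,i)\mapsto\theta_i(b):=\gamma_i(b)b$$
*is a bijection from $B\times\{0,\dots,n-1\}$ onto $V$. For each $b$, the $n$ points $f(\theta_i b)$ are distinct. If $x=\theta_i(b)$, then $i$ and $\gamma_i(b)$ are determined by $f(x)$.*

*Proof.* By (F3) and a Borel linear order, there are such objects $B_*,\gamma_i^*$ for $V_*\subseteq Z$. Pull them back by $f$. Given $x\in V$, there is a unique pair $(z,i)$ with $f(x)=\gamma_i^*(z)z$. Then $(\gamma_i^*(z)^{-1}x,i)$ is the unique preimage of $x$. ∎

We call $(\theta_i b)_{i<n}$ the *block* with *root* $b$. The maps $\theta_i$ preserve every invariant measure.

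In a product $X\times\mathbb N$, the group acts trivially on $\mathbb N$.

**Lemma 2.2 (Hilbert's hotel).**

1. *If $X\times\mathbb N$ embeds in $Z$, then so does $X\sqcup Z$.*
2. *If $X_n\times\mathbb N$ embeds in $Z$ for each $n\in\mathbb N$, then so does $\bigsqcup_nX_n$.*

*If the given embeddings commute with given maps to a space $Y$, then so do the resulting ones.*

*Proof.* Given $\varphi:X\times\mathbb N\to Z$, put $\iota(x)=\varphi(x,0)$. Let $\sigma:Z\to Z$ send $\varphi(x,j)$ to $\varphi(x,j+1)$ and fix all other points. Then $\iota$ and $\sigma$ are embeddings with disjoint images, which proves (1). For (2), construct $\iota_n,\sigma_n$ for each $n$. The embeddings $\sigma_0\cdots\sigma_{n-1}\iota_n$ have pairwise disjoint images. ∎

## 3. An 8-generator in the absence of invariant measures

**Proposition 3.1.** *Every $G$-space $X$ without invariant measures has an 8-generator.*

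As in [T], finitely additive invariant measures arise in the proof. Hochman [H2, §1] suggested that their failure of countable additivity might be exploited by coding. We record this failure with one bit per block.

*Proof.* Call an invariant Borel subset of $X$ *good* if it admits an equivariant Borel map into a negligible subset of $2^G\times2^G=4^G$. Invariant Borel subsets of good sets are good, and hence so are countable unions of good sets. By (F5), it suffices to show that $X$ is good.

**Step 1: cells with disjoint sets of roots.** The space $X$ is aperiodic, so (F4) gives an equivariant Borel map $f:X\to\mathrm{AP}$.

Use (F3) to split $\mathrm{AP}$ into two Borel halves that are matched within orbits. Call one half $R_1$, split the other in the same way, and continue. This gives disjoint Borel sets $R_1,R_2,\dots$ and $2^n$-to-one Borel maps
$$\rho_n:\mathrm{AP}\to R_n,\qquad\rho_n(y)=\gamma_n(y)y,$$
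with $\gamma_n:\mathrm{AP}\to G$ Borel.

On any $G$-space with an equivariant Borel map $f$ to $\mathrm{AP}$, define $\rho_n(x)=\gamma_n(f(x))x$. These maps have pairwise disjoint images. The $\rho_n$-fibre containing $x$ is
$$\{\gamma_n(y)^{-1}\gamma_n(f(x))\,x:\ y\in\mathrm{AP},\ \rho_n(y)=\rho_n(f(x))\}.$$
Put $C^{(n)}=\rho_n^{-1}\rho_n(C)$ for Borel $C$. By the displayed formula, this operation commutes with pullback under equivariant maps over $\mathrm{AP}$. Fibres have at most $2^n$ points, so $\nu(C^{(n)})\le2^n\nu(C)$ for every invariant measure $\nu$.

**Step 2: finite additivity off a good set.** Give $X$ a zero-dimensional Polish topology, with the same Borel sets, in which the action is continuous [K, §13]. Let $\mathcal A$ be a countable $G$-invariant algebra of clopen sets that is a base. Consider the following countably many conditions on $x$, where $C,C'\in\mathcal A$, $g\in G$ and $n\ge1$:
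$$d_x(C\cup C')=d_x(C)+d_x(C'\setminus C),\qquad d_x(gC)=d_x(C),\qquad d_x(C^{(n)})\le2^nd_x(C).$$

Each is the pullback of the same condition about coordinate cylinders in $4^G$, under $(\hat C,\hat C')$, $(\hat C,\hat C)$ and $(f,\hat C)$ respectively. In the third case we work in $\mathrm{AP}\times2^G$. By (1), each condition about cylinders fails only on a negligible set. So the set of $x\in X$ where some condition fails is good. Let $X'$ be its complement.

**Step 3: covers of small density.** Let $S$ be the Stone space of $\mathcal A$, and identify $\mathcal A$ with the algebra of clopen subsets of $S$. Then $X$ is an invariant Polish subspace of the compact metrizable space $S$. Hence $X=\bigcap_jO_j$ for some decreasing open sets $O_j\subseteq S$. Write $O_j$ as an increasing union of clopen sets $O_{j,l}$.

For $x\in X'$, the function $d_x$ is an invariant finitely additive probability on $\mathcal A$. It therefore extends to an invariant measure $m_x$ on $S$. Since $X$ has no invariant measure, $m_x(X)=0$.

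Take the least $j$ with $m_x(O_j)<1/8$. Then take successively the least $l_1<l_2<\cdots$ with $m_x(O_j\setminus O_{j,l_n})<8^{-n-1}$. Set
$$C_1(x)=O_{j,l_1},\qquad C_n(x)=O_{j,l_n}\setminus O_{j,l_{n-1}}\quad(n\ge2).$$
These members of $\mathcal A$ cover $X$, and $d_x(C_n(x))\le8^{-n}$. They are invariant Borel functions of $x$, because $m_x(O_j)=\sup_l d_x(O_{j,l})$.

**Step 4: recording the cover.** Define the Borel set
$$D=\{\rho_n(x):\ n\ge1,\ x\in X',\ x\in C_n(x)\}.$$
The images of the $\rho_n$ are disjoint, so $\rho_n^{-1}D$ agrees with $C_n(x)^{(n)}$ on the orbit of $x\in X'$. Therefore
$$Gx\subseteq\bigcup_n\rho_n^{-1}D\qquad\text{and}\qquad\sum_nd_x(\rho_n^{-1}D)\le\sum_{n\ge1}4^{-n}<1.\tag{2}$$

Now consider the points of $\mathrm{AP}\times2^G$ that satisfy (2) with $D$ replaced by $D_*=\{(y,z):z(1)=1\}$. They form an invariant Borel set. This set is negligible, since by (1) an ergodic measure $\nu$ carried by it would satisfy $1\le\sum_n\nu(\rho_n^{-1}D_*)<1$. The map $(f,\hat D)$ sends $X'$ into this set. So $X'$ is good, and hence so is $X$. ∎

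## 4. Proof of Theorem B

As Hochman does for $\mathbb Z$, we reduce the alphabet by passing to an induced action. Some care is needed because a code does not directly reveal stabilizers.

**Lemma 4.1.** *Let $X$ be aperiodic, and let $B\subseteq X$ be a Borel set meeting every orbit. There is a Borel set $A\subseteq B$ with $\hat A(X)\subseteq\mathrm{AP}$.*

*Proof.* By (F4), choose $A_0$ with $\hat A_0(X)\subseteq\mathrm{AP}$. Consider the countably many candidates $B$ and $B\cap g^{-1}A_0$, $g\in G$.

Suppose that $\hat B$ takes finitely many values on an orbit $O$. Each value has a coordinate equal to 1, so $O\subseteq FB$ for some finite $F$. On $O$ we then have $A_0=\bigcup_{g\in F}g(B\cap g^{-1}A_0)$. Since $\hat A_0$ takes infinitely many values on $O$, so does the code of some $B\cap g^{-1}A_0$.

Thus on each orbit some candidate has a code with infinitely many values. Let $A$ agree on that orbit with the first such candidate. ∎

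*Proof of Theorem B.* We may assume that $X\neq\emptyset$ and $1\in K=K^{-1}$.

**Step 1: fixing a marker shape.** Given $s,t,u\in G$, write $S=K\cup\{s,s^{-1}\}$ and $M=S\{1,s,t,ts\}$. Let $B_{s,t,u}$ be the set of $a\in X$ such that
$$sa\notin Ka,\qquad ta,\,tsa\notin S\{a,sa\},\qquad ua\notin Ma.\tag{3}$$
Every $a$ belongs to some $B_{s,t,u}$. Indeed, $s$ and $u$ exist because the orbit is infinite. The unsuitable $t$ form finitely many cosets of subgroups of infinite index, and these cannot cover $G$ by Neumann's lemma [N].

Partition $X$ into countably many invariant Borel sets $X_n$, on each of which a single $B_{s,t,u}$ meets every orbit. The spaces $X_n\times\mathbb N$ have the same property and have no invariant measure. The conclusion of the theorem says exactly that $X$ embeds in the $G$-space
$$\{z\in2^G:\ \forall g\in G\ \forall k\in K\ \ (z(g)=z(kg)=1\Rightarrow kgz=gz)\}.$$
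By Lemma 2.2, we may therefore assume that a single $B_{s,t,u}$ meets every orbit of $X$.

**Step 2: a recognizable marker.** In any $G$-space, call $x,y$ *adjacent* if $x\ne y$ and $y\in Sx$.

By (F2), take a maximal Borel subset of $B_{s,t,u}$ whose points $a$ have pairwise disjoint sets $(M\cup\{u\})a$. It meets every orbit. Lemma 4.1 gives a Borel subset $A$ of it with $\hat A(X)\subseteq\mathrm{AP}$. Put
$$T=A\cup sA\cup tA,\qquad N=MA.$$
By (3) and the disjointness, $T$ is $K$-separated, and its only adjacent pairs are the pairs $\{a,sa\}$ with $a\in A$. Moreover,
$$ST\subseteq N,\qquad tsA\subseteq N\setminus T,\qquad uA\cap N=\emptyset.$$

Let $D\subseteq X\setminus N$ be any set without adjacent pairs, and put $P=T\cup D$. Then $P$ is $K$-separated, and
$$A=\{x:\ x,\,sx,\,tx\in P,\ \ tsx\notin P\}.\tag{4}$$
The inclusion $\subseteq$ is clear. If $x$ belongs to the right side, then $tx\ne tsx$, so $x\ne sx$. Hence $\{x,sx\}$ is an adjacent pair in $P$, and so equals $\{a,sa\}$ for some $a\in A$. The case $x=sa$ is impossible because $tsa\notin P$. This proves (4).

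**Step 3: room for four sets.** Let $A_*=\{z\in2^G:z(1)=1\}$. Let $Z$ consist of the points of $\mathrm{AP}$ whose orbits miss $uA_*\cap MA_*$. Then $\hat A(X)\subseteq Z$.

Choose a maximal Borel set $V_*\subseteq Z\setminus MA_*$ without adjacent pairs. Each point of $Z\cap MA_*$ is moved out of $MA_*$ by an element of $uM^{-1}$. So finitely many translates of $V_*$ cover $Z$. In particular, $V_*$ meets each orbit of $Z$ in an infinite set. Also, finitely many translates of $V=\hat A^{-1}(V_*)\subseteq X\setminus N$ cover $X$.

Apply Lemma 2.1 with $f=\hat A$ and $n=4$, obtaining a set of roots $W$ and maps $\theta_0,\dots,\theta_3:W\to V$. Two points of one block are never adjacent, since they have distinct images in $V_*$.

Join two distinct roots if their blocks contain adjacent points. This graph has bounded degree. Let $J\subseteq W$ be a Borel maximal independent set. Then $\bigcup_i\theta_i(J)$ has no adjacent pairs. Composing maps $X\to V\to W\to J$ gives a bounded-to-one Borel map $r:X\to J$ with $r(x)\in Gx$. We may redefine $r$ to be the identity on $J$.

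**Step 4: an induced action.** Let $\Gamma$ be the countable group generated by the following Borel bijections of $J$.

* For $g\in G$ and clopen $U\subseteq2^G$ with $U\cap gU=\emptyset$ and $U\cup gU\subseteq A_*$: act by $g$ on $\hat J^{-1}(U)$, by $g^{-1}$ on $\hat J^{-1}(gU)$, and trivially elsewhere.
* For $g\in G$: act by $g$ on $\{x\in J:g\hat J(x)=\hat J(x)\}$, and trivially elsewhere.

If $x,gx\in J$, then one of these maps sends $x$ to $gx$. So the $\Gamma$-orbits are the sets $J\cap Gx$. By induction on word length, every element of $\Gamma$ has the form $x\mapsto g(x)x$, where $g(x)\in G$ is determined by $\hat J(x)$.

There is no $\Gamma$-invariant measure on $J$. Such a measure $\nu$ would be preserved by all Borel partial injections of $J$ that respect orbits. Then
$$C\mapsto\int_J|C\cap r^{-1}(w)|\,d\nu(w)$$
would be a finite nonzero $G$-invariant measure on $X$. To check invariance under $g$, split $C$ into countably many Borel sets on which both $r$ and $x\mapsto r(gx)$ are injective.

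In particular, $\Gamma$ is infinite. By Proposition 3.1 for $\Gamma$, there are Borel sets $D_1,D_2,D_3\subseteq J$ whose $\Gamma$-translates separate the points of $J$. Put $D_0=J$ and
$$P=T\cup\bigcup_{i=0}^3\theta_i(D_i).$$

By Step 2, $P$ is $K$-separated and $A$ is $\hat P$-readable. Hence all the sets $D_i=\{w\in W:\theta_i(w)\in P\}$ are $\hat P$-readable, including $J$.

Suppose that $\hat P(x)=\hat P(y)$. After translating both points, we may assume that $x\in J$, and then $y\in J$. Each $\gamma\in\Gamma$ acts on $x$ and $y$ by the same element of $G$. So $\gamma x\in D_i\iff\gamma y\in D_i$ for all $\gamma$ and $i$, and therefore $x=y$. ∎

## 5. Proof of Theorem A

We may take $I=\{0,\dots,k-1\}$ or $I=\mathbb N$. By Theorem B, we may assume that $\mathcal E(X)\ne\emptyset$. All invariant measures are nonatomic, since $X$ is aperiodic.

Choosing a generator separately for each measure need not give a Borel partition. We therefore give a direct construction in which every choice is Borel in the measure.

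### 5.1. A Borel choice of data to encode

Fix a countable algebra $\mathcal A$ generating the Borel sets. Let $\mathcal P$ be the countable set of finite partitions into members of $\mathcal A$. Fix a refining sequence $(\alpha_n)$ in $\mathcal P$ that separates points, with $\alpha_0$ trivial. Fix also a refining sequence $(\beta_r)$ of finite partitions generating $\mathcal F$. For a finite partition $\xi$, put
$$\xi^{[r]}=\beta_r\vee g_0^{-1}\xi\vee\dots\vee g_r^{-1}\xi,$$
and let $\mathcal F[\xi]$ be the $\sigma$-algebra generated by all the $\xi^{[r]}$. For finite $\eta$, the quantity $H_\mu(\eta\mid\mathcal F[\xi])=\lim_rH_\mu(\eta\mid\xi^{[r]})$ is Borel in $\mu$.

The next lemma is modelled on the inverse limit formulas for Rokhlin entropy in [S2, AS].

**Lemma 5.1.** *There is a Borel function $\tilde h:\mathcal E(X)\to[0,\infty]$, with $\tilde h(\mu)\le h(\mu\mid\pi)$, that has the following property. For each $R<\infty$ one can choose, as Borel functions of $\mu\in\{\tilde h<R\}$, partitions $\xi_1,\xi_2,\ldots\in\mathcal P$ and integers $r_1,r_2,\dots$ such that the $\xi_j$ together separate points and*
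$$\sum_jH_\mu(\xi_j\mid\zeta_j)<R,\qquad\text{where }\ \zeta_j=(\xi_1\vee\dots\vee\xi_{j-1})^{[r_j]}.$$

*Proof.* Define Borel functions of $\mu$ by
$$a_\mu(n,m)=\inf_{\eta\in\mathcal P}\Big(H_\mu(\eta\mid\mathcal F[\alpha_n])+H_\mu(\alpha_m\mid\mathcal F[\alpha_n\vee\eta])\Big),\qquad a_\mu(n)=\sup_ma_\mu(n,m).$$
Let $\tilde h(\mu)=a_\mu(0)$ if $a_\mu(n)\to0$, and $\tilde h(\mu)=\infty$ otherwise.

Let $\gamma$ be as in the definition of $h(\mu\mid\pi)$, with $H_\mu(\gamma\mid\mathcal F)<\infty$. Fix $n,m$ and $\epsilon>0$. By martingale convergence, there are a finite coarsening $\gamma'$ of $\gamma$ and an $r$ with $H_\mu(\alpha_m\mid\gamma'^{[r]})<\epsilon$. Approximate $\gamma'$ closely in measure by some $\eta\in\mathcal P$ with the same number of pieces. Then
$$H_\mu(\alpha_m\mid\eta^{[r]})<\epsilon,\qquad H_\mu(\eta\mid\mathcal F[\alpha_n])<H_\mu(\gamma\mid\mathcal F[\alpha_n])+\epsilon.$$
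Thus $a_\mu(n)\le H_\mu(\gamma\mid\mathcal F[\alpha_n])$. The right side equals $H_\mu(\gamma\mid\mathcal F)<\infty$ for $n=0$, and it decreases to 0 because the $\alpha_n$ generate. Hence $\tilde h(\mu)\le h(\mu\mid\pi)$.

Now suppose that $\tilde h(\mu)<R$, and put $\epsilon=(R-\tilde h(\mu))/4$. Let $k_0=0$. For $i\geq1$, let $k_i>k_{i-1}$ be least with $a_\mu(k_i)<2^{-i}\epsilon$. Let $\eta_i$ be the first member of $\mathcal P$ attaining the infimum $a_\mu(k_i,k_{i+1})$ to within $2^{-i-1}\epsilon$. Take
$$(\xi_1,\xi_2,\dots)=(\eta_0,\alpha_{k_1},\eta_1,\alpha_{k_2},\dots).$$
Conditioning on more can only reduce entropy, so
$$\sum_jH_\mu(\xi_j\mid\mathcal F[\xi_1\vee\dots\vee\xi_{j-1}])\le\tilde h(\mu)+2\epsilon.$$
Finally, let $r_j$ be least such that conditioning on $\zeta_j$ instead increases the $j$-th term by less than $2^{-j}\epsilon$. ∎

The rest of the proof uses only that $\tilde h(\mu)<H(p)$ for every ergodic $\mu$.

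### 5.2. Parameters

For each $\mu\in\mathcal E(X)$ we can choose the following data.

**(P1)** A rational $\lambda\in(0,1)$, an integer $m$, and a finitely supported probability vector $q$ on $I$, with $q_0,q_1>0$ and all $mq_i$ integers, such that
$$\lambda q_i<p_i\ \text{ for all }i,\qquad\tilde h(\mu)<R:=\frac\lambda m\log|Q|.$$
Here $Q\subseteq I^m$ is the set of words in which each $i$ occurs exactly $mq_i$ times. No word in $Q$ is constant, and $|Q|\ge2$.

To obtain these, first choose $\lambda$ with $\lambda H(p)>\tilde h(\mu)$. Take $q$ rational and close to a long normalized truncation of $p$. Then take $m$ large and use $m^{-1}\log|Q|\to H(q)$.

**(P2)** A rational $\varepsilon>0$ with $m\varepsilon<p_i-\lambda q_i$ for $i=0,1$. In particular, $m\varepsilon<1-\lambda$.

**(P3)** A finite set $F\subseteq G$ containing 1, and a set $U_0\in\mathcal A$, such that
$$U:=U_0\cup(X\setminus F^{-1}U_0)\quad\text{satisfies}\quad\mu(U)<\varepsilon/2.$$
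To obtain these, take $0<\mu(U_0)<\varepsilon/4$ and use ergodicity to choose $F$. Note that $Fx$ meets $U$ for every $x$.

There are countably many possible tuples of data, and the conditions are Borel in $\mu$. So $\mathcal E(X)$ splits into countably many Borel sets $\mathcal M_n$, on each of which one tuple works.

**Proposition 5.2.** *Let $X'=e^{-1}(\mathcal M_n)\times\mathbb N$, with $\pi(x,j)=\pi(x)$. After removing an invariant negligible set from $X'$, there is a Borel colouring $c:X'\to I$ such that $(\pi,\hat c)$ is injective and $c$ has distribution $p$ under every ergodic measure.*

### 5.3. Proof of Proposition 5.2

The ergodic measures of $X'$ are the copies of the measures in $\mathcal M_n$. We denote such a copy again by $\mu$, and the corresponding copy of its fibre by $X_\mu$. On $X_\mu$ we use the data (P1)–(P3), and the partitions $\xi_j,\zeta_j$ that Lemma 5.1 gives for $R$. We will discard countably many invariant negligible sets.

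Fix a Borel injection $\iota:X'\to[0,1]$. For Borel $C$, the functions
$$t\mapsto\mu(C\cap\{\iota\le t\}),\qquad t\mapsto\mu(F\{\iota\le t\})$$
are continuous and nondecreasing, and vanish at 0. The least $t$ at which either attains a value depending in a Borel way on $\mu$ is again Borel in $\mu$. All sets of prescribed measure below are cut out in this way, simultaneously on all the $X_\mu$.

**Step 1: a marker that names the measure.** Choose a Borel injection
$$\tau:\mathcal E(X')\to\big(0,\ \varepsilon/(2|F|^2)\big)\setminus\mathbb Q.$$
Choose a Borel set of the form $T=FT_0$ with $\mu(T)=\tau(\mu)$ for all $\mu$. Put
$$N=U\cup FF^{-1}T.$$
Then $T\subseteq N$ and $\mu(N)<\varepsilon$.

By (1), we may assume that $d_x(T)=\tau(\mu)$ for all $x\in X_\mu$. The function $\delta$ takes rational values on finite orbits, so $\hat T(X')\subseteq\mathrm{AP}$. For each block size, fix a partition of $X'$ into blocks by applying Lemma 2.1 to $\hat T:X'\to\mathrm{AP}$.

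**Step 2: slots.** Call an $m$-block *dirty* if it meets $N$, and *clean* otherwise. The dirty blocks have total measure less than $m\varepsilon$. On them, put $c=1$ on $T$ and $c=0$ off $T$.

The clean blocks have total measure greater than $\lambda$. Choose a Borel set $L$ of roots of clean blocks with $\mu(L)=\lambda/m$ for all $\mu$. Call its elements *slots*. The block of each slot will be coloured by an element of $Q$.

Colour each remaining clean block with a constant colour, so that the blocks receiving colour $i$ have total measure
$$p_i-\lambda q_i-\mu(\text{points of dirty blocks with colour }i).$$
By (P1) and (P2) these numbers are nonnegative, and their sum is exactly the available measure. Any null remainder of blocks gets colour 0. However the slots are filled, $c$ will have distribution $p$.

From now on, "readable" means $(\pi,\hat c)$-readable. We claim that, however the slots are filled,
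$$T=F\,\{x:\ c\equiv1\text{ on }Fx\}.\tag{5}$$
The inclusion $\subseteq$ holds because $T=FT_0$. Conversely, suppose that $c\equiv1$ on $Fx$. The set $Fx$ meets $U\subseteq N$, and $c=0$ on $N\setminus T$, so $Fx$ meets $T$. Hence $Fx\subseteq FF^{-1}T\subseteq N$, which forces $Fx\subseteq T$.

Thus $T$ is readable, and so are all the block structures. The measure $\mu$ with $x\in X_\mu$ is readable, since $d_x(T)=\tau(\mu)$. The set $L$ is readable too: a root is a slot exactly when its $m$-block misses $T$ and has a nonconstant colouring. Finally, the element of $Q$ stored in a slot is readable.

**Step 3: messages.** We now regard $Q$ as an alphabet. By Lemma 5.1 and (P1), we can choose integers $n_j$, Borel in $\mu$, such that
$$\sum_j\left(\frac{H_\mu(\xi_j\mid\zeta_j)}{\log|Q|}+\frac1{n_j}\right)<\frac\lambda m=\mu(L).\tag{6}$$
Discard the orbits in $X_\mu$ that meet a $\mu$-null atom of some $\xi_j\vee\zeta_j$. On $X_\mu$, let $B_j$ be the set of roots of $n_j$-blocks.

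For $b\in B_j$, let $u=(u_i)$ and $v=(v_i)$ list the atoms of $\xi_j$ and of $\zeta_j$ containing the successive points of its block. Put
$$P(u\mid v)=\prod_{i<n_j}\mu(u_i\mid v_i).$$
For fixed $v$ this is a probability distribution in $u$. By Kraft's inequality, there is a prefix-free code over $Q$ that gives each $u$ of positive probability a codeword of length
$$\left\lfloor\frac{-\log P(u\mid v)}{\log|Q|}\right\rfloor+1.$$
Fix one such code for each finite table of lengths. The codebook is then a Borel function of $(\mu,j,v)$. Let $w_j(b)$ be the codeword of $u$.

The block maps preserve $\mu$ and their images partition the space. Therefore
$$\int_{B_j}|w_j(b)|\,d\mu(b)\le\frac{H_\mu(\xi_j\mid\zeta_j)}{\log|Q|}+\frac1{n_j}.\tag{7}$$

**Step 4: storing the messages.** We use a greedy transport that the decoder can replay. This idea comes from Seward's work [S0, S1].

Initially all slots are empty. Perform rounds $j=1,2,\dots$, each consisting of steps $t=0,1,\dots$. At step $t$ of round $j$, every $b\in B_j$ that has not yet stored all of $w_j(b)$ examines the point $g_tb$. If that point is an empty slot, $b$ stores its next letter there. No conflicts occur, since $g_t$ acts injectively. The procedure is Borel.

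At each step, the set of newly filled slots has the same measure as the set of roots that write. By (6) and (7), the set of slots that are never filled has positive $\mu$-measure. By ergodicity it meets almost every orbit. Discard the other orbits.

Now every message is stored completely. Indeed, given $b\in B_j$, some $g_tb$ is a slot that is never filled, so $b$ must have finished before step $t$ of round $j$.

Put a fixed element of $Q$ in every unused slot. This completes the definition of $c$.

**Step 5: decoding.** We show by induction on $j$ that two things are readable: the atom of $\xi_j$ containing a point, and the set of slots filled by the end of round $j$.

Assume this for all earlier rounds. The atom of $\zeta_j$ is then readable, since it is determined by $\mu$, $\pi$ and translates of the earlier $\xi_i$. Hence $B_j$ is readable, and so is the codebook of each $b\in B_j$.

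By an inner induction on $t$, the following are readable just before step $t$:

* the set of empty slots;
* the prefix of $w_j(b)$ that $b\in B_j$ has stored so far.

Indeed, the code is prefix-free, so $b$ has finished exactly when this prefix is a codeword. It is therefore readable whether $b$ writes at step $t$. If it does, the letter it writes is the content of the slot $g_tb$, which is readable. A slot $\ell$ becomes filled at this step exactly when $g_t^{-1}\ell$ writes. This completes the inner induction.

It follows that $w_j(b)$ is readable, and hence so is the list of $\xi_j$-atoms along the block of $b$. By the last assertion of Lemma 2.1, the $\xi_j$-atom of every point is readable. This completes the outer induction.

So two points with the same image under $(\pi,\hat c)$ lie in the same $X_\mu$ and in the same atom of every $\xi_j$. They are therefore equal. ∎

### 5.4. Conclusion of the proof

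Let $X_n$ be the set of $x\in e^{-1}(\mathcal M_n)$ none of whose copies was discarded in Proposition 5.2. The remainder $X_\infty=X\setminus\bigcup_nX_n$ is invariant and negligible. By Theorem B, $X_\infty\times\mathbb N$ embeds in $2^G\subseteq I^G$.

Thus for every $n\le\infty$ we have an embedding $X_n\times\mathbb N\to Y\times I^G$ whose first coordinate is $\pi$. Let $Z$ be the union of their images. An ergodic measure on $Z$ is carried by one of the images, necessarily with $n<\infty$. So it gives the function $(y,z)\mapsto z(1)$ the distribution $p$. By (F1), the same holds for every invariant measure on $Z$.

Lemma 2.2 gives an embedding $X\to Z$ whose first coordinate is $\pi$. By equivariance it has the form $(\pi,\hat c)$, and this $c$ proves Theorem A. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 1.* Suppose that the entropy condition holds. If there is no exception, apply Theorem A. Otherwise, some invariant Borel set $X_0$ of full measure for the exceptional measure embeds in $k^G$. By Theorem A, so does $(X\setminus X_0)\times\mathbb N$. Now apply Lemma 2.2(1).

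Conversely, let $c$ be a $k$-generator with partition $\alpha$. Then $h(\mu)\le H_\mu(\alpha)\le\log k$ for every ergodic $\mu$. Seward [S2, Theorem 1.3] proved that if a generating partition of a free ergodic action satisfies $H_\mu(\alpha)=h(\mu)<\infty$, then its translates are independent. So $h(\mu)=\log k$ implies that $\hat c_*\mu$ is the uniform Bernoulli measure. Since $\hat c$ is injective, this happens for at most one $\mu$. ∎

*Proof of Corollary 2.* Let $\mathcal I$ be the $\sigma$-algebra of invariant sets. The Rokhlin entropy of a possibly non-ergodic $\mu$ is the infimum of $H_\mu(\gamma\mid\mathcal I)$ over countable partitions $\gamma$ that generate together with $\mathcal I$. Both "only if" statements are immediate.

(1) Suppose that all invariant measures have finite Rokhlin entropy. If $h$ were unbounded on $\mathcal E(X)$, we could choose distinct ergodic $\mu_n$ with $h(\mu_n)\ge2^n$ and put $\mu=\sum_{n\ge1}2^{-n}\mu_n$. Every $\gamma$ as above generates modulo each $\mu_n$, so
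$$H_\mu(\gamma\mid\mathcal I)=\sum_n2^{-n}H_{\mu_n}(\gamma)=\infty.$$
This is a contradiction. So $h$ is bounded, and Theorem A applies.

(2) We may assume that $\mathcal E(X)\neq\emptyset$. Partition $X$ according to the least $k\ge2$ with $\tilde h(e(x))<\log k$. The pieces are invariant and Borel. The proof of Theorem A used only the bound on $\tilde h$, so the $k$-th piece has a $k$-generator. ∎

## 7. Proof of Theorem C

Let $\Omega\subseteq\Sigma^G$, with $\Sigma$ finite. That $\Omega$ is a strongly irreducible shift of finite type means that there is a finite symmetric set $L\subseteq G$ containing 1 such that:

* **(i)** $z\in\Omega$ if and only if every restriction $(gz)|_L$ belongs to a given set of allowed patterns;
* **(ii)** whenever $z,z'\in\Omega$ and $E,E'\subseteq G$ satisfy $LE\cap E'=\emptyset$, some point of $\Omega$ agrees with $z$ on $E$ and with $z'$ on $E'$.

By compactness, it makes no difference whether (ii) is required only for finite sets.

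Let $X$ be free and without invariant measures. Call a Borel colouring $c:X\to\Sigma$ *legal* if $\hat c(X)\subseteq\Omega$. Given one legal colouring, we must find a legal generator. We do this by making a sparse generator from Theorem B readable.

**Lemma 7.1.** *Let $c$ be legal, $E\subseteq G$ finite, and $z\in\Omega$. Let $D\subseteq X$ be a Borel set such that the sets $L^2Ed$, $d\in D$, are pairwise disjoint. There is a legal $c'$ that equals $c$ off $LED$ and satisfies $c'(hd)=z(h)$ for all $h\in E$ and $d\in D$.*

*Proof.* For $d\in D$, property (ii) gives $z_d\in\Omega$ equal to $z$ on $E$ and to $\hat c(d)$ off $LE$. Take the first of the finitely many possibilities. Put $c'(hd)=z_d(h)$ for $h\in LE$, which is well defined by freeness. Each window $Lx$ meets at most one of the sets $LEd$, so $c'$ is legal by (i). ∎

**Step 1: an avoidable pattern.** By faithfulness, two distinct symbols $a,b$ occur in $\Omega$. We find a finite set $Q\subseteq G$ and points $z_b,z_*\in\Omega$ such that $z_b\equiv b$ on $Q$, while $z_*$ is not identically $b$ on any $Qg$. We use the local lemma in the manner of [B].

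Choose $Q$ of size $n$ such that the sets $Lq$, $q\in Q$, are disjoint. For uniformly random $\omega\in2^G$, let
$$S=\{g:\ \omega(g)=1\text{ and }\omega\equiv0\text{ on }Lg\setminus\{g\}\}.$$
This set is $L$-separated. The event $Qg\cap S=\emptyset$ has probability $(1-2^{-|L|})^n$. It depends only on the coordinates in $LQg$, so it shares coordinates with at most $(n|L|)^2$ events of the same form. For large $n$, the Lovász local lemma and compactness give an $S$ that meets every $Qg$. By (ii) and compactness, there are $z_*,z_b\in\Omega$ with $z_*\equiv a$ on $S$ and $z_b\equiv b$ on $Q$.

**Step 2: a background with many flags.** Call $x$ a *flag* of a colouring if the colouring is identically $b$ on $Qx$. By (F2), take a maximal Borel set $M\subseteq X$ such that the sets $L^2Qx$, $x\in M$, are disjoint. Lemma 7.1 gives a legal $c_1$ for which every point of $M$ is a flag.

By maximality, there is a finite $F_0$ such that every $F_0x$ meets $M$. Let $F$ be a union of $2|L|+1$ disjoint right translates of $F_0$. By freeness,
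$$|Fx\cap M|>2|L|\quad\text{for every }x.\tag{8}$$

**Step 3: breaking symmetries.** Fix $k\ne1$ in $G$. We claim that for infinitely many $h$ there is $z\in\Omega$ with $z(h)\ne z(hk)$.

By shift invariance, this property of $h$ depends only on $hkh^{-1}$. By faithfulness it holds for some $h$. This proves the claim if $k$ has infinite centralizer. Otherwise $hkh^{-1}\notin L$ for all but finitely many $h$, and (ii) proves the claim.

Put
$$E_*=QF,\qquad R=(QF)^{-1}L\cup L^2,\qquad\Lambda=RE_*\setminus\{1\}.$$
For each $k\in\Lambda$ choose $h_k\in G$ and $z_k\in\Omega$ with $z_k(h_k)\ne z_k(h_kk)$, and put $E_k=\{h_k,h_kk\}$. By the claim, we can arrange that $RE_*$ and the sets $RE_k$ are pairwise disjoint.

Let $E=E_*\cup\bigcup_kE_k$. By (ii), some $z\in\Omega$ agrees with $z_*$ on $E_*$ and with $z_k$ on each $E_k$.

**Step 4: inserting the generator.** Apply Theorem B with $K=(RE)^{-1}RE$. It gives a Borel set $P$ such that $\hat P$ is injective and the sets $REd$, $d\in P$, are disjoint. Apply Lemma 7.1 to $c_1,E,z,P$ to obtain a legal colouring $c_2$. We claim that
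$$x\in P\iff Fx\text{ contains no flag of }c_2,\text{ and }c_2(h_kx)=z(h_k)\text{ for all }k\in\Lambda.\tag{9}$$

The forward implication follows from the choice of $z_*$ and $z$.

Conversely, suppose that $x$ satisfies the right side. The sets $Qy$, for $y\in Fx\cap M$, are disjoint, and each contains a point where $c_1$ and $c_2$ differ. By (8), $QFx$ contains more than $2|L|$ such points.

All changed points lie in the sets $LE_jd$, where $j\in\Lambda\cup\{*\}$ and $d\in P$. If $QFx$ meets $LE_jd$, then $x\in RE_jd$. So $QFx$ meets only one of these sets. Since $|LE_k|\le2|L|$ for $k\in\Lambda$, that set is $LE_*d$ for some $d\in P$.

Hence $x=kd$ with $k\in RE_*$. If $k\ne1$, then $c_2(h_kx)=z(h_kk)\ne z(h_k)$, a contradiction. So $x=d\in P$, which proves (9).

By (9), $P$ is $\hat c_2$-readable. Since $\hat P$ is injective, so is $\hat c_2$. ∎

**Example.** Let $S\subseteq G\setminus\{1\}$ be finite, nonempty and symmetric. The proper $(|S|+1)$-colourings of the Cayley graph of $(G,S)$ form a shift of finite type. It is strongly irreducible and faithful, because proper partial colourings extend greedily. By (F2) and Theorem C, every free $G$-space without invariant measures has a generator that is also a proper $(|S|+1)$-colouring of its Schreier graph.
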